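\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{re}[thm]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\var}{var}

\begin{document}

\title{A minor theorem for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A section of a group is a quotient of a subgroup. We prove that, for every
finite group $A$, the finite groups satisfying the laws of $A$ are
well-quasi-ordered by sections. Equivalently, this holds for the finite groups
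with bounded exponent, bounded chief factors, and nilpotent sections of bounded
class. Every section-closed class of such groups is therefore described by
finitely many excluded sections, and is recognised on subgroups with a bounded
number of generators. The theorem remains true when the groups carry a tensor on
a normal subgroup. For elementary abelian groups this is the tensor restriction
theorem of Blatter, Draisma, and Rupniewski, of which we obtain a new proof. Our
argument combines Hall's system normalisers with Ramsey's theorem in an
ultraproduct.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Sections of finite groups}

This paper is about an analogue of the graph minor theorem \cite{RS} for finite
groups. Subgroups and quotients play the roles of deletion and contraction.

\begin{de}
A group $G$ is a {\em section} of a group $H$ if $G$ is isomorphic to a quotient
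of a subgroup of $H$. For a finite group $A$, the {\em variety} $\var(A)$ is the
class of groups that satisfy all laws of $A$.
\end{de}

Finitely generated groups in $\var(A)$ are finite, and the finite groups in
$\var(A)$ are precisely the sections of the finite powers $A^n$; see
\cite[Chapter 1]{Neumann}.

Our starting point is the tensor restriction theorem of Blatter, Draisma, and
Rupniewski \cite{BDR}: tensors of a fixed order over a fixed finite field are
well-quasi-ordered by restriction. For an odd prime $p$, a group of exponent $p$
and class two is described by an alternating bilinear map $V \times V \to W$.
Restricting to a subspace of $V$ and projecting $W$ gives a section, and in this
way their theorem yields a minor theorem for these groups.

That theorem rests on polynomials of bounded degree, and these no longer suffice
when the groups are not nilpotent. Already in $\var(S_3)$ one meets arbitrary
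sums of characters $\FF_2^n \to \{\pm 1\} \subseteq \FF_3$. Such functions are
not well-quasi-ordered by restriction (Remark~\ref{re:Circuits}). We show that
the groups nevertheless are.

\subsection{The minor theorem}

\begin{thm}[Minor theorem for finite groups] \label{thm:Minor}
Fix a finite group $A$, and let $G_1,G_2,\ldots$ be finite groups in $\var(A)$.
Then $G_i$ is a section of $G_j$ for some $i<j$.
\end{thm}

No assumption is made on $A$; in particular, it need not be solvable. The
hypothesis can also be stated without mentioning $A$. By
\cite{OP,KN} (see \cite[Chapter 5]{Neumann}), a class of finite groups lies in
some $\var(A)$ if and only if three quantities are bounded on it: the exponent,
the orders of the chief factors, and the class of the nilpotent sections.

\begin{ex}
Some hypothesis is needed, as the groups of prime order show. Bounding the
exponent and the derived length is not enough either. Vaughan-Lee \cite{VL}
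found a locally finite variety of solvable $2$-groups with uncountably many
subvarieties; see also \cite{Olshanskii}. Each subvariety is determined by its
finite groups, while a countable well-quasi-order has only countably many
downward closed subsets.
\end{ex}

\begin{ex}
Neither subgroups nor quotients suffice on their own, even for groups of odd
prime exponent $p$ and class two. No extraspecial group is a proper quotient of
another. For $n \geq 2$, let $G_n$ be the group in this variety with generators
$x_1,\ldots,x_{2n}$ and the single relation
$[x_1,x_2]\cdots[x_{2n-1},x_{2n}]=1$. Its centre is its derived subgroup, so an
embedding $G_n \to G_m$ is injective on abelianisations. It would take an
alternating tensor of rank $2n$ to a multiple of one of rank $2m$, which forces
$n=m$.
\end{ex}

\subsection{Consequences of the minor theorem}

Call a class of finite groups {\em section-closed} if it contains all sections
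of its members.

\begin{cor} \label{cor:Main}
Fix a finite group $A$, and let $\cX$ be a section-closed class of finite groups
in $\var(A)$.
\begin{enumerate}
\item Every descending chain of section-closed subclasses of $\cX$ is eventually
constant.
\item There are finitely many finite groups $G_1,\ldots,G_k$ such that $\cX$
consists of the finite groups in $\var(A)$ that have no $G_l$ as a section.
\item There is an $r$ such that an arbitrary finite group lies in $\cX$ if and
only if all its subgroups generated by $r$ elements do.
\item Whether a group lies in $\cX$ can be decided from its multiplication table
in polynomial time.
\item Every real function on $\cX$ that does not increase on passing to sections
has a well-ordered set of values.
\end{enumerate}
\end{cor}

\begin{proof}
A counterexample to (1) or (5) gives a sequence that contradicts
Theorem~\ref{thm:Minor}. For (2), take the minimal finite groups in $\var(A)$
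outside $\cX$; they form an antichain. By the Oates--Powell theorem \cite{OP},
$\var(A)$ is defined by laws in some finite number $r$ of variables. Increase
$r$ until each $G_l$ has $r$ generators. A group with section $G_l$ then has an
$r$-generator subgroup with quotient $G_l$, and (3) follows. Finally, $\cX$
contains only finitely many $r$-generator groups, so (3) implies (4).
\end{proof}

When $\cX$ consists of all finite groups in $\var(A)$, item (3) is the
Oates--Powell theorem itself. We do not reprove that theorem, but extend it from
varieties to classes that need not be closed under direct products.

\subsection{The equivariant restriction theorem}

Theorem~\ref{thm:Minor} and the tensor restriction theorem have a common
generalisation. Let $\FF$ be a finite field. A {\em $d$-way tensor} on a group
$N$ is a map $N^d \to \FF$ that is a homomorphism to $(\FF,+)$ in each variable.

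\begin{thm}[Equivariant restriction theorem] \label{thm:Equivariant}
Fix a finite group $A$, a finite field $\FF$, and $d \geq 1$. For $i \in \NN$,
let $G_i$ be a finite group in $\var(A)$, let $N_i$ be a normal subgroup of
$G_i$, and let $T_i$ be a $d$-way tensor on $N_i$. Then there are $i<j$, a
subgroup $S \leq G_j$, a surjective homomorphism $\pi:S \to G_i$, and a normal
subgroup $M$ of $S$ contained in $N_j$, such that $\pi(M)=N_i$ and
\[ T_j(m_1,\ldots,m_d)=T_i(\pi m_1,\ldots,\pi m_d)
\quad \text{for all } m_1,\ldots,m_d \in M. \]
\end{thm}

The tensors are not assumed to be invariant under conjugation.
Theorem~\ref{thm:Minor} is the case $T_i=0$. At the other extreme, let $G_i=N_i$
be an $\FF$-vector space and let $T_i$ be $\FF$-multilinear. Lifting an
$\FF$-basis of $G_i$ along $\pi$ gives an $\FF$-linear map $G_i \to G_j$ that
pulls $T_j$ back to $T_i$. This is the tensor restriction theorem. The case
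$G_i=N_i \rtimes K_i$ says that a group acting on the underlying space can be
carried along in a restriction.

\subsection{Proof strategy: repairing errors in an ultraproduct}

We encode each group by a function $f$ on a subgroup $H$ of a power of a fixed
finite group. Given a sequence of such pairs, we form the ultraproduct $\bH$. We
then try to send the generators of one $H_i$ into $\bH$ so that $f$ takes the
correct value on every word, and we repair the errors one at a time.

A repair rests on two observations. First, by Ramsey's theorem, the product of
suitably many independent copies of a tuple cannot be detected by $f$. Second,
suppose that the last copy is exchanged for a tuple that looks the same except
for one error. Then precisely this error appears in the product, and repeating
the operation cancels it.

For tensors this is essentially the whole proof. For groups, every new element
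brings new chief factors, and all old generators must act on these in a
prescribed way. This is not a polynomial condition. We handle it by using only
{\em pure} elements, each of which involves one centraliser of a chief factor.
The remaining interference between old and new elements is recorded by a single
limit homomorphism from $\bH$ to a finite group, and we cancel it with elements
that $f$ does not detect.

The proof does not use the results of \cite{BDR}. It uses the odd order theorem
\cite{FT} once, and only for non-solvable groups. It gives no bound on the size
of the excluded sections.

\subsection{Further relations to the literature}

The tensor restriction theorem is the finite-field counterpart of Draisma's
Noetherianity theorem for polynomial functors \cite{Draisma}. The latter has
been extended to alternating tensors of unbounded order by Nekrasov
\cite{Nekrasov}, and to combined actions of symmetric and general linear groups
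by Chiu, Danelon, Draisma, Eggermont, and Farooq \cite{CDDEF}. Our repairs are
arranged by degree, in the spirit of the inductions in \cite{Draisma,BDR}.

Well-quasi-orders have been applied to subgroups of powers of a finite group,
and to more general algebras, by Aichinger, Mayr, and McKenzie \cite{AMM}. Pol
and Strickland \cite{PS} use them for categories of finite abelian $p$-groups
and epimorphisms. We are not aware of an earlier minor theorem for $\var(A)$.

Several of our tools are borrowed. For solvable groups, the subgroups $D_K$
below are P.~Hall's relative system normalisers \cite{Hall}; see
\cite[Chapter I]{DH}. Lemma~\ref{lm:Null} is a finite form of polynomial
recurrence along IP-sets, as in \cite{BFM}. Ultraproducts were brought to
questions about polynomials of bounded degree by Erman, Sam, and Snowden
\cite{ESS}, among others.

A locally finite variety whose finite groups are well-quasi-ordered by sections
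satisfies the descending chain condition on subvarieties. We do not know whether
the converse holds.

\subsection{Organisation of this paper}

Section~\ref{sec:Pure} introduces pure elements and tame functions.
Section~\ref{sec:Tame} proves a restriction theorem for tame functions. We first
deduce it from a correction lemma, and then prove that lemma.
Section~\ref{sec:Sections} shows that tame functions detect both sections and
tensors, which gives Theorem~\ref{thm:Equivariant}.

\section{Pure elements and tame functions} \label{sec:Pure}

\subsection{Frames}

Let $H$ be a finite group. Choose a chief series and a Sylow $2$-subgroup
$\Sigma$ of $H$. Let $R$ be the group of elements of $H$ that normalise
$(\Sigma \cap M)N$ for every non-abelian factor $M/N$ of the series. For such a
factor, $(R \cap M)/(R \cap N)$ embeds into the normaliser of a Sylow
$2$-subgroup of $M/N$, which is solvable by the odd order theorem. Hence $R$ is
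solvable. For every prime $p$, choose a Hall $p'$-subgroup $Q_p$ of $R$.

\begin{de}
These choices form a {\em frame} of $H$. For a normal subgroup $K$ of $H$ we set
\[ D_K:=\bigcap_p N_H(Q_p \cap K). \]
\end{de}

If $F$ is a finite abelian group, then a frame of $H$ extends to a frame of
$H \times F$ with Hall subgroups $Q_p \times F_{p'}$.

\begin{lm} \label{lm:Frame}
Let $K$ be a normal subgroup of $H$.
\begin{enumerate}
\item If $K' \subseteq K$ is normal in $H$, then $D_K \subseteq D_{K'}$.
\item The group $D_K \cap K \cap Q_p$ is normal in $D_K$ and has $p$-power index
in $D_K \cap K$.
\item If $K$ centralises a chief factor $M/N$ of $H$, then $M=(D_K \cap M)N$.
\end{enumerate}
\end{lm}

\begin{proof}
Item (1) is clear. Write $R_K:=R \cap K$ and $Y_p:=Q_p \cap K$. Then $Y_p$ is a
Hall $p'$-subgroup of $R_K$, and it equals $R_K$ if $p$ does not divide $|H|$.

A factor $M/N$ of the chosen series either has $K \cap M \subseteq N$, and then
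$K$ centralises it, or it has $M=(K \cap M)N$, and then
$(\Sigma \cap M)N=(\Sigma \cap K \cap M)N$. So $R_K$ consists of the elements of
$K$ that normalise $(\Sigma \cap K \cap M)N$ for the non-abelian factors of the
second type. Hence $N_H(\Sigma \cap K)$ normalises $R_K$, and
$N_K(\Sigma \cap K) \subseteq R_K$. The Frattini argument now gives
$N_K(R_K)=R_K$. So $D_K \cap K$ is a subgroup of $R_K$ that normalises $Y_p$,
and (2) follows.

For (3), let $g \in M$ and set $N_0:=K \cap N$. Then $[g,K] \subseteq N_0$, and
this remains true if we multiply $g$ by an element of $N_0$. The conjugate
$(\Sigma \cap K)^g$ is a Sylow subgroup of $(\Sigma \cap K)N_0$. After such a
multiplication we may therefore assume that $g$ normalises $\Sigma \cap K$, and
hence $R_K$. Now $[g,R_K] \subseteq N_1:=R \cap N_0$. So $Y_p^g$ is a Hall
$p'$-subgroup of $Y_pN_1$, and is conjugate to $Y_p$ under $N_1$. The
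$N_1$-conjugacy class of $Y_p$ has $p$-power size, since $Y_p \cap N_1$ is a
Hall $p'$-subgroup of $N_1$. These sizes are coprime for distinct $p$, so $N_1$
is transitive on the product of the classes. Hence $gN_1$ meets $D_K$.
\end{proof}

\subsection{Pure elements}

Fix a finite group $B$, and let $H \leq B^n$ be a subgroup with a frame.

\begin{de}
A {\em control} is a normal subgroup $L$ of $H$ of index at most $|B|$. Let
$O_L$ be the intersection of all normal subgroups of $H$ that are not contained
in $L$, with $O_H:=H$. The elements of $P_L:=D_L \cap O_L$ are called
{\em pure}. A {\em letter} is an element of some $P_L$, with its control $L$
recorded.
\end{de}

We will constantly use the following restatement of the definition of $O_L$.
\begin{equation} \label{eq:Pure}
\begin{gathered}
\text{If a letter does not lie in a normal subgroup $K$,}\\
\text{then its control contains $K$.}
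\end{gathered}
\end{equation}

\begin{lm} \label{lm:Generate}
Every normal subgroup of $H$ is generated by the letters that it contains.
\end{lm}

\begin{proof}
Let $M/N$ be a chief factor of $H$, with centraliser $L$. It suffices to show
that $L$ is a control and that $M=(P_L \cap M)N$.

Suppose that $K_1,\ldots,K_k$ are normal subgroups, none of them contained in
$L$. Then the iterated commutator $[M,K_1,\ldots,K_k]$ maps onto $M/N$, and
hence so does $M \cap K_1 \cap \cdots \cap K_k$. The kernels of the $n$
coordinate projections intersect trivially, so one of them lies in $L$, and $L$
is a control. By the same argument $O_L \cap M$ maps onto $M/N$. Now apply
Lemma~\ref{lm:Frame}(3) to the chief factor $(O_L \cap M)/(O_L \cap N)$.
\end{proof}

\subsection{Tame functions}

Fix $d \geq 1$ and a finite abelian group $E=\bigoplus_p E_p$ of square-free
exponent $e$. So each $E_p$ is an $\FF_p$-vector space.

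\begin{de}
A function $f:H^d \to E$ is {\em tame} if it has the form
\[ f(h_1,\ldots,h_d)=\sum_{t=1}^n f_t(h_{1,t},\ldots,h_{d,t}),
\qquad f_t:B^d \to E, \]
where the $p$-component of each summand is invariant under left multiplication
by $Q_p^d$, for every prime $p$.
\end{de}

By a {\em word} $w$ we mean a $d$-tuple $(w_1,\ldots,w_d)$ of elements of a free
group. For a tuple $y$ of group elements we write
\[ w[y]:=f(w_1(y),\ldots,w_d(y)). \]
Since $\var(B)$ is locally finite, the words in a given finite set of variables
fall into finitely many classes modulo the laws of $B$.

\begin{lm}[Local structure] \label{lm:Local}
Let $f$ be tame and let $\Gamma$ be the group generated by a finite set of
letters. Then on $\Gamma^d$ the function $f$ is a sum of {\em pieces}
$f' \circ \psi^d$. For each piece there are a prime $p$ and a set $\cL$ of at
most $2^{|B|}$ controls of the given letters such that:
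\begin{enumerate}
\item $\psi$ is a homomorphism from $\Gamma$ onto a group $\Gamma'$ of order at
most $|B|$, and $f'$ takes values in $E_p$;
\item $\psi$ kills each given letter whose control is not in $\cL$; and
\item $\psi$ maps $\Gamma \cap \bigcap \cL$ onto a normal $p$-subgroup $\Pi$ of
$\Gamma'$.
\end{enumerate}
\end{lm}

\begin{proof}
The pieces are the $p$-components of the summands. Let $\phi$ be the $t$-th
coordinate projection. Let $\cL$ consist of those controls of the given letters
that contain $\ker\phi$, and put $K:=\bigcap \cL$, with $K=H$ if $\cL$ is empty.
By \eqref{eq:Pure}, $\phi$ kills the letters whose controls are not in $\cL$.
The other letters generate a subgroup $D$ of $D_K$, by Lemma~\ref{lm:Frame}(1).
We have $\phi(\Gamma)=\phi(D)$, and $\phi(\Gamma \cap K)=\phi(D \cap K)$ because
$K \supseteq \ker\phi$. By Lemma~\ref{lm:Frame}(2), $Z:=D \cap K \cap Q_p$ is
normal in $D$ and $(D \cap K)/Z$ is a $p$-group. By tameness we can take
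$\Gamma':=\phi(D)/\phi(Z)$.
\end{proof}

In this situation, let $\fa_m$ be the kernel of
$\FF_p[\Gamma'^m] \to \FF_p[(\Gamma'/\Pi)^m]$. The $|\Pi|$-th power of the
augmentation ideal of $\FF_p[\Pi]$ is zero, so for $m \geq 1$ we have
\begin{equation} \label{eq:Nilpotent}
\fa_m^{m|B|}=0.
\end{equation}

\subsection{Polynomiality}

\begin{de}
Let $\Gamma$ be generated by a set of letters. Tuples
$b_1,b_2,\ldots \in \Gamma^m$ are {\em orthogonal}, relative to these letters,
if for each control $L$ of one of the letters at most one $b_l$ lies outside
$L^m$. For a finite set $S$ of indices, $b_S$ is the product of the $b_l$ with
$l \in S$, in increasing order.
\end{de}

\begin{lm} \label{lm:Polynomial}
Let $b_1,\ldots,b_k \in \Gamma^m$ be orthogonal, with $k \geq 2^{|B|}+m|B|$.
Then for all $a,a' \in \Gamma^m$, all tuples $u$ in $\Gamma$, and all words $w$,
\[ \sum_{S \subseteq \{1,\ldots,k\}} (-1)^{|S|}\, w[a\,b_S\,a',u]=0. \]
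\end{lm}

\begin{proof}
The contribution of one piece is the value of a linear map
$\FF_p[\Gamma'^m] \to E_p$ at the image of $a(1-b_1)\cdots(1-b_k)a'$. At least
$m|B|$ of the $b_l$ map into $\Pi^m$, so this image is zero by
\eqref{eq:Nilpotent}.
\end{proof}

\section{The restriction theorem for tame functions} \label{sec:Tame}

\subsection{The main result}

\begin{thm} \label{thm:Tame}
Fix $B,E,d$ as above and $r \geq 1$. For $i \in \NN$, let $H_i \leq B^{n_i}$ be
a subgroup with a frame, a tame function $f_i:H_i^d \to E$, and normal subgroups
$N_{i,1}=H_i,\ N_{i,2},\ldots,N_{i,r}$. Then there are $i<j$ and a subgroup
$\Lambda \leq H_i \times H_j$ such that $f_i$ and $f_j$ pull back to the same
function on $\Lambda^d$, and $\Lambda \cap (N_{i,s} \times N_{j,s})$ projects
onto $N_{i,s}$ for every $s$.
\end{thm}

\begin{re} \label{re:Circuits}
The invariance under the $Q_p$ cannot be omitted. Embed $\FF_2^{n-1}$ into a
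power of $\{\pm 1\}$ using all its characters. Then every function
$\FF_2^{n-1} \to \FF_3$ is a sum of functions of one coordinate. For $n \geq 5$,
let $f_n$ be the indicator function of a circuit with $n$ elements. It is
invariant under no nonzero translation, so a linear map that pulls $f_m$ back to
$f_n$ is injective. It then takes one circuit into the other, so $n=m$.
\end{re}

The proof of Theorem~\ref{thm:Tame} occupies the rest of this section.

\subsection{The ultraproduct}

Fix a non-principal ultrafilter on $\NN$, to which the phrase ``almost all $i$''
refers. Let $\bH \in \var(B)$ be the ultraproduct of the $H_i$, with the induced
function $f$ and subgroups $N_s$. Apart from the $N_s$, a {\em normal subgroup}
of $\bH$ will always be an ultraproduct of normal subgroups of bounded index. A
homomorphism from $\bH$ to a finite group is {\em internal} if it is an
ultraproduct of homomorphisms.

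Controls and the groups $P_L$ are defined in $\bH$ by taking ultraproducts.
Statement \eqref{eq:Pure} holds in $\bH$ by \L o\'s's theorem. So do
Lemmas~\ref{lm:Local} and~\ref{lm:Polynomial}, because finitely many letters
generate a finite group.

In $\bH$ or in $H_i$, a {\em kind} is a pair $\kappa=(L,s)$ of a control and a
{\em sort} $s \in \{1,\ldots,r\}$, and $P_\kappa:=P_L \cap N_s$. From now on a
letter is an element of some $P_\kappa$, with its kind recorded.

\begin{de}
A {\em parameter set} $W$ is a finite set of letters of $\bH$ together with a
normal subgroup $K_W$ that is contained in their controls. We write
$U \subseteq W$ if $W$ contains the letters of $U$ and $K_W \subseteq K_U$. The
{\em $W$-type} of an element $h$ consists of the coset $hK_W$ and the function
$w \mapsto w[h,W]$.
\end{de}

Parameter sets form a directed set, and for each $W$ there are finitely many
$W$-types. For almost all $i$ we can regard $W$ as a parameter set in $H_i$,
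with $\bH/K_W=H_i/K_W$ and with the same values $w[W]$. This identifies the
kinds in $\bH$ and in $H_i$ whose controls contain $K_W$. For such a kind
$\kappa$, the same $W$-types occur in $P_\kappa$ on both sides.

In either group, define
\[ I_{\kappa,W}:=\langle\, h^{-1}h' : h,h' \in P_\kappa
\text{ have the same $W$-type}\,\rangle. \]
This group lies in $K_W$ and decreases as $W$ grows. It is the smallest subgroup
of $P_\kappa$ whose left cosets are unions of $W$-type classes. There are only
finitely many unions of classes. Hence, for almost all $i$, it consists of the
same $W$-types in $H_i$ as in $\bH$.

\subsection{Null products}

\begin{lm} \label{lm:Null}
Let $\Gamma \leq \bH$ be generated by a set of letters, let
$z_1,z_2,\ldots \in \Gamma^m$ be orthogonal, let $a \in \Gamma^m$, and let $u$
be a finite tuple in $\Gamma$. Then there is a finite nonempty set $S$ such that
$w[a z_S,u]=w[a,u]$ for all words $w$.
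\end{lm}

\begin{proof}
Let $v(S)$ be the function $w \mapsto w[az_S,u]$. These functions lie in a
finite abelian group of exponent dividing $e$. Write
$v(S)=\sum_{S' \subseteq S}\hat v(S')$. By Lemma~\ref{lm:Polynomial} there is a
$k_0$ such that $\hat v(S')=0$ for $|S'| \geq k_0$. By Ramsey's theorem we may
pass to a subsequence on which $\hat v(S')=\hat v_{|S'|}$ depends only on
$|S'|$. Then $v(S)=\sum_{k<k_0}\binom{|S|}{k}\hat v_k$, and this equals
$v(\emptyset)$ when $|S|=e \cdot k_0!$.
\end{proof}

The next lemma lets us change the value of a homomorphism without changing a
type.

\begin{lm} \label{lm:Adjust}
Let $\phi$ be a homomorphism, not necessarily internal, from $\bH$ to a finite
group, and let $\kappa$ be a kind. Every sufficiently large parameter set $U'$
has the following property: for each $b \in \phi(I_{\kappa,U'})$ and each
parameter set $W'$, some $h \in P_\kappa$ has $\phi(h)=b$ and the same $W'$-type
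as $1$.
\end{lm}

\begin{proof}
The elements $b$ that satisfy the conclusion for all $W'$ form a subgroup $Z$.
Indeed, given $h_1$ for $b_1$ over $W'$, choose $h_2$ for $b_2$ over
$W' \cup \{h_1\}$, and take $h_1h_2$.

Say that $(b,b')$ {\em occurs over $W$} if two elements of $P_\kappa$ of the
same $W$-type have these $\phi$-values. If $U'$ is large, then every pair that
occurs over $U'$ occurs over all $W$. It suffices to show that $b^{-1}b' \in Z$
for such a pair.

Given $W'$, we may assume that $K_{W'}$ lies in the control of $\kappa$. Choose
$h_m,h'_m \in P_\kappa$ with values $b,b'$ and with the same type over
$W' \cup \{h_1,\ldots,h_{m-1}\}$. After passing to a subsequence, all $h_m$ are
congruent modulo $K_{W'}$. The elements $z_m:=h_{2m-1}^{-1}h_{2m}$ then lie in
$K_{W'}$, so they are orthogonal relative to the letters of $W'$ and the $h_m$.
By Lemma~\ref{lm:Null}, some nonempty product $z_S$ has the $W'$-type of $1$.
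Replace its last factor $h_{2m}$ by $h'_{2m}$. This preserves the $W'$-type and
changes the $\phi$-value from $1$ to $b^{-1}b'$.
\end{proof}

\subsection{States}

Let $H=H_i$. We list {\em all} letters of $H$ as $x=(x_j)_{j \in J}$ and call
the indices $j$ {\em colours}. The letter $x_j$ has kind
$\kappa_j=(L_j,s_j)$. By Lemma~\ref{lm:Generate}, the $x_j$ of sort $s$ generate
$N_{i,s}$; in particular, $x$ generates $H$. For a normal subgroup $K$ of $H$,
put $J(K):=\{j : L_j \supseteq K\}$.

\begin{de}
A {\em state over $W$} is a tuple $\alpha \in \bH^J$ in which each $\alpha_j$ is
given as a possibly empty product of letters of sort $s_j$, subject to the
following conditions.
\begin{enumerate}
\item[(S1)] We have $\alpha_j \equiv x_j \bmod K_W$. If $L_j \supseteq K_W$,
then all letters of $\alpha_j$ have control $L_j$.
\item[(S2)] If $L$ is the control of a letter of $\alpha_j$, then there is an
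isomorphism $\bH/L \to H/L_j$ that sends $\alpha_l$ to $x_l$ for every
$l \in J$, and $u$ to $u$ for every letter $u$ of $W$.
\end{enumerate}
The state is {\em exact on $J' \subseteq J$ over $W$} if $w[\alpha,W]=w[x,W]$
for every word $w$ that involves only the colours in $J'$ and the letters of
$W$.
\end{de}

A state over $W$ is also a state over every $U \subseteq W$. States exist: if
$L_j \supseteq K_W$, take for $\alpha_j$ a letter of kind $\kappa_j$ congruent
to $x_j$, and otherwise take the empty product. Condition (S1) then holds by
\eqref{eq:Pure}, and it implies (S2).

Since $x$ generates $H$, the control $L$ in (S2) determines $L_j$. Comparing
with (S1), we also find:
\begin{equation} \label{eq:Coarse}
\text{if a letter of $\alpha_j$ has control $L \supseteq K_W$, then $L=L_j$.}
\end{equation}

\subsection{The correction lemma}

Fix an integer $\rho \geq 1$ and a parameter set $V$. A kind, letter, or colour
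is {\em coarse} if its control contains $K_V$, and {\em fine} otherwise. Let
$V^+$ be obtained from $V$ by adding, for every coarse kind $\kappa$, one letter
of each $V$-type that occurs in $P_\kappa$. We keep $K_{V^+}=K_V$.

The next two definitions apply both in $H$ and in $\bH$. In them $K$ is a normal
subgroup of index $\rho$, and $W \supseteq V$.

\begin{de}
We call $K$ {\em $W$-stable} if $KK_W=KK_V$, and $KI_{\kappa,W}=KI_{\kappa,V}$
for all coarse kinds $\kappa$ whose control contains $K$. A {\em $W$-witness
set} for $K$ consists of the following letters, for each kind $\kappa$ whose
control contains $K$:
\begin{enumerate}
\item if $\kappa$ is coarse, one element of $I_{\kappa,W}$ from each coset of
$K$ that meets $I_{\kappa,V}$;
\item if $\kappa$ is fine, one element of $P_\kappa$ from each coset of $K$ that
meets $P_\kappa$.
\end{enumerate}
\end{de}

A $W$-stable $K$ has a $W$-witness set, and this has at most $\rho r2^\rho$
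elements. Both notions persist when $W$ is replaced by a smaller parameter set
containing $V$. In $H$ we regard a witness set as a set of colours.

\begin{de}
Let $X$ be a finite index set. An {\em entry of depth $k$ over $W$} for $(K,X)$
is given by a set $W^\circ$ of letters of $W$, a word $w$, and tuples
$b_1,\ldots,b_k \in (\langle W^\circ \rangle \cap K)^X$ that are orthogonal
relative to $W^\circ$. Its value at a tuple $y$ indexed by $X$ is
\[ \xi(y):=\sum_{S \subseteq \{1,\ldots,k\}} (-1)^{k-|S|}\,
w[b_S\,y,W^\circ]. \]
For $X \subseteq J(K)$, a state $\alpha$ is {\em exact on $\xi$} if
$\xi(\alpha)=\xi(x)$, where both tuples are restricted to $X$.
\end{de}

Entries of depth $0$ are just words. On the other hand, the $b_l$ lie in the
controls of the $x_j$ with $j \in X$, and by (S2) they lie in the controls of
the letters of the corresponding $\alpha_j$. So Lemma~\ref{lm:Polynomial} gives
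\begin{equation} \label{eq:Deep}
\xi(\alpha)=\xi(x)=0 \quad \text{if } k \geq 2^{|B|}+|X||B|
\end{equation}
for every state $\alpha$ over $W$.

Given a state $\alpha^0$ over $W$, we call a state $\alpha$ {\em close to
$\alpha^0$} if $\alpha_j \in \alpha^0_j I_{\kappa_j,W}$ for all coarse colours
$j$ with $|H:L_j|<\rho$.

\begin{lm}[Correction lemma] \label{lm:Correction}
Let $c,k \geq 0$ and $U \supseteq V^+$. There is a $W \supseteq U$ such that the
following holds for almost all $i$.

Let $K$ be a $W$-stable normal subgroup of $H=H_i$ of index $\rho$, with a
$W$-witness set $Y$. Let $C \subseteq J(K) \setminus Y$ have size $c$, and put
$X:=Y \cup C$. Let $\alpha^0$ be a state over $W$ that is exact over $W$
\begin{itemize}
\item on $J(K')$ for all normal subgroups $K' \supsetneq K$,
\item on $Y \cup C'$ for all $C' \subsetneq C$, and
\item on all entries of depth $k+1$ for $(K,X)$.
\end{itemize}
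Then for every state $\alpha$ over $U$ close to $\alpha^0$ there is a state
$\alpha'$ over $U$, also close to $\alpha^0$, such that:
\begin{enumerate}
\item $w[\alpha',U]=w[\alpha,U]$ if $w$ omits a colour in $C$, or if the colours
in $J(K)$ that occur in $w$ all lie in $J(K')$ for a single $K' \supsetneq K$;
\item $\xi(\alpha')=\xi(\alpha)+\xi(\alpha^0)-\xi(x)$ for every entry $\xi$ of
depth $k$ over $U$ for $(K,X)$.
\end{enumerate}
\end{lm}

\subsection{Proof of Theorem~\ref{thm:Tame} from the correction lemma}

We first show that exactness can be checked on boundedly many colours.

\begin{lm} \label{lm:Bounded}
Let $K$ be $W$-stable with $W$-witness set $Y$. Let $\alpha$ be a state over
$V^+$ that is exact over $V^+$ on $Y \cup C$ for all
$C \subseteq J(K) \setminus Y$ with $|C|<d|B|$. Then $\alpha$ is exact over
$V^+$ on $J(K)$.
\end{lm}

\begin{proof}
Let $j \in J(K) \setminus Y$. We claim that $x_j$ is congruent modulo
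$K \cap K_V$ to a product $c_j$ of letters from $V^+$ and $Y$. If $j$ is fine,
take the witness of kind $\kappa_j$ in $x_jK$; both it and $x_j$ lie in $K_V$ by
\eqref{eq:Pure}. If $j$ is coarse, take $g \in V^+$ of the same kind and
$V$-type as $x_j$. Then $g^{-1}x_j \in I_{\kappa_j,V} \subseteq K_V$, and we
multiply $g$ by the witness of kind $\kappa_j$ in $g^{-1}x_jK$.

In the free group on $V^+ \cup J(K)$, replace each such generator $j$ by
$n_j:=c_j^{-1}j$. Let $\tau_j$ be the endomorphism that kills $n_j$ and fixes
the other members of the new basis. Let $F$ be either $w \mapsto w[x,V^+]$ or
$w \mapsto w[\alpha,V^+]$. In both cases the value of $n_j$ lies in the controls
of all letters involved; for $\alpha$ this follows from (S1) and (S2). So in
each piece from Lemma~\ref{lm:Local}, $n_j$ maps into $\Pi$.

Expand the image of $w$ in $\FF_p[\Gamma'^d]$ by writing each occurrence of
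$n_j^{\pm 1}$ as $1+(n_j^{\pm 1}-1)$. The operator $\prod_{j \in C}(1-\tau_j)$
retains only terms that have a factor in $\fa_d$ for each $j \in C$. By
\eqref{eq:Nilpotent}, it therefore annihilates $F$ when $|C| \geq d|B|$.
Expanding $1=\prod_j(\tau_j+(1-\tau_j))$, we obtain $F$ as an integer
combination of the functions $F \circ \prod_{j \notin C}\tau_j$ with $|C|<d|B|$.
The coefficients do not depend on $F$, and by assumption these functions are the
same for $x$ and $\alpha$.
\end{proof}

\begin{prop} \label{prop:Level}
Given $\rho$ and $V$, there is a $W \supseteq V$ such that the following holds
for almost all $i$. Let $\alpha$ be a state over $W$ that is exact over $W$ on
$J(K)$ for all $K$ of index less than $\rho$. Then some state over $V$ is exact
over $V$ on $J(K)$ for all $W$-stable $K$ of index $\rho$, and also for all $K$
of index at most $\rho$ for which $\alpha$ is exact on $J(K)$ over $W$.
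\end{prop}

\begin{proof}
Put $k_0:=2^{|B|}+(\rho r2^\rho+d|B|)|B|$. We run through stages $(c,k)$ with
$0 \leq c<d|B|$ and $0 \leq k<k_0$, with $c$ increasing and, for fixed $c$, with
$k$ decreasing. Each stage has an input and an output parameter set, which are
the sets $W$ and $U$ of Lemma~\ref{lm:Correction}. We choose these backwards:
the last output is $V^+$, and each input is the output of the preceding stage.
Let $W$ be the first input. Choose a $W$-witness set $Y_K$ for every $W$-stable
$K$ of index $\rho$.

At the start of stage $(c,k)$ we have a state $\alpha^0$ that, over the input
set, is exact on the following:
\begin{itemize}
\item $J(K)$, for all $K$ of index at most $\rho$ that are not $W$-stable of
index $\rho$ and for which $\alpha$ was exact;
\item $Y_K \cup C$, for all $W$-stable $K$ of index $\rho$ and all $C$ with
$|C|<c$; and
\item the entries of depth $k+1$ for $(K,Y_K \cup C)$, for these $K$ and all $C$
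with $|C|=c$.
\end{itemize}
For $k=k_0-1$ the last item is automatic, by \eqref{eq:Deep}.

Starting from $\alpha^0$, apply Lemma~\ref{lm:Correction} $e-1$ times for each
pair $(K,C)$ with $|C|=c$, always with the same $\alpha^0$. By item (2), this
multiplies the error on each entry of depth $k$ for $(K,Y_K \cup C)$ by $e$, and
so removes it. By item (1), it does not affect words on $Y_K \cup C'$ when
$C' \neq C$ and $|C'| \leq c$. Nor does it affect words on $J(K'')$ when
$K'' \neq K$ has index at most $\rho$, because $J(K) \cap J(K'')=J(KK'')$ and
$KK'' \supsetneq K$. So we arrive at a state as required for the next stage.
After the last stage, apply Lemma~\ref{lm:Bounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Tame}]
We prove the following claim by induction on $\rho$: for every parameter set
$V_0$ and almost all $i$, some state over $V_0$ is exact over $V_0$ on $J(K)$
for all $K$ of index at most $\rho$. For $\rho=0$ this is the existence of
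states.

For $\rho \geq 1$, put $q:=\rho+\rho r2^\rho+1$. Construct
$V_0 \subseteq V_1 \subseteq \cdots \subseteq V_q$, where $V_{l+1}$ is the set
given by Proposition~\ref{prop:Level} for $V=V_l$. Let $K$ have index $\rho$. As
$l$ increases, $KK_{V_l}$ decreases at most $\rho$ times. There are at most
$r2^\rho$ kinds $\kappa$ whose control contains $K$. For each of them,
$KI_{\kappa,V_l}$ decreases at most $\rho$ times once $\kappa$ has become
coarse. So for some $l<q$, the group $K$ is $V_{l+1}$-stable relative to
$V=V_l$. Take a state over $V_q$ from the induction hypothesis, and apply
Proposition~\ref{prop:Level} for $l=q-1,\ldots,0$. This proves the claim.

Now let $\rho:=|B|^{2^{|B|}}$, take a state $\alpha$ as in the claim, and set
$\Delta(w):=w[\alpha]-w[x]$ for words $w$ on $J$. Let $\theta_K$ be the
endomorphism of the free group on $J$ that kills the colours outside $J(K)$.
These endomorphisms commute, and $\Delta \circ \theta_K=0$ for all $K$ of index
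at most $\rho$. So the operator $\prod_K(1-\theta_K)$, taken over these $K$,
fixes $\Delta$.

On the other hand, apply Lemma~\ref{lm:Local}. Each piece of $w \mapsto w[x]$ is
fixed by $\theta_K$, where $K=\bigcap\cL$. Each piece of $w \mapsto w[\alpha]$
is fixed by $\theta_K$, where $K$ is the intersection of the controls $L_j$
determined by the members of $\cL$ through (S2). All these $K$ have index at
most $\rho$. Hence the same operator annihilates $\Delta$, and $\Delta=0$.

The equations $\Delta(w)=0$ and the conditions $\alpha_j \in N_{s_j}$ are finite
in number, modulo the laws of $B$. So they hold for representatives of the
$\alpha_j$ in $H_{i'}$ for some $i'>i$. The pairs $(x_j,\alpha_j)$ then generate
the required subgroup $\Lambda$ of $H_i \times H_{i'}$.
\end{proof}

\subsection{Good pairs}

It remains to prove Lemma~\ref{lm:Correction}. We fix $\rho,V,c,k$, and consider
only parameter sets that contain $V^+$.

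A {\em configuration}, in $H$ or in $\bH$, consists of an internal surjective
homomorphism $\phi$ onto a group $\Theta$ of order $\rho$, and a family of
letters $\gamma=(\gamma_j)_{j \in X}$ whose controls contain $\ker\phi$. Here
$X=Y \sqcup C$, with $|Y| \leq \rho r2^\rho$ and $|C|=c$. The configuration is
{\em $W$-regular} if $\ker\phi$ is $W$-stable and $(\gamma_y)_{y \in Y}$ is a
$W$-witness set for it.

The {\em shape} of a configuration consists of $\Theta,Y,C$ and, for each
$j \in X$, the sort of $\gamma_j$, the image $\Theta_j$ of its control, and the
value $t_j:=\phi(\gamma_j)$. There are finitely many shapes up to isomorphism,
and we fix a representative of each. The {\em $W$-profile} consists of:
\begin{itemize}
\item the shape, and the values of $\phi$ on the letters of $W$;
\item the set of all pairs $(\phi(h),hK_W)$, where $h$ runs over the group; and
\item the cosets $\gamma_jK_W$ and the function $w \mapsto w[\gamma,W]$.
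\end{itemize}
There are finitely many $W$-profiles. The $W$-profile determines the profiles
over smaller parameter sets, the group $(\ker\phi)K_W$, and the kinds of the
coarse letters $\gamma_j$.

\begin{de}
A {\em pair} $(\phi,\gamma,\beta)$ is a configuration in $\bH$ together with a
tuple $\beta \in \bH^X$, where each $\beta_j$ is given as a product of letters
of the same sort as $\gamma_j$. The pair is {\em $W$-good} if the configuration
is $W$-regular and the following hold.
\begin{enumerate}
\item[(G1)] We have $\beta_j \equiv \gamma_j \bmod K_W$. If $\gamma_j$ is
coarse, then the letters of $\beta_j$ have the same control as $\gamma_j$. If
$L$ is the control of a letter of $\beta_j$, then there is an isomorphism
$\bH/L \to \Theta/\Theta_j$ that sends $\beta_l$ to $t_l$ for every $l \in X$,
and $u$ to $\phi(u)$ for every letter $u$ of $W$.
\item[(G2)] We have $w[\beta,W]=w[\gamma,W]$ if $w$ omits an index in $C$, or if
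the groups $\Theta_j$ for the indices $j$ occurring in $w$ have nontrivial
intersection.
\item[(G3)] We have $\xi(\beta)=\xi(\gamma)$ for all entries of depth $k+1$ over
$W$ for $(\ker\phi,X)$.
\end{enumerate}
The $W$-profile of a pair is that of its configuration, together with the
function $w \mapsto w[\beta,W]$.
\end{de}

A $W$-good pair is also good over every smaller parameter set. For an
ultrafilter $\cU$ on the set of pairs, $\cU$-almost all pairs have the same
shape, and the same $W$-profile for each fixed $W$. The pointwise limit of their
homomorphisms is a homomorphism $\phi_\cU:\bH \to \Theta$, which need not be
internal.

\begin{lm} \label{lm:Compact}
For every $U$ there is a $W \supseteq U$ with the following property. For each
$W$-good pair there are an ultrafilter $\cU$ on the set of pairs and a parameter
set $U'$ with $U \subseteq U' \subseteq W$, such that:
\begin{enumerate}
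\item for every $W'$, $\cU$-almost all pairs are $W'$-good;
\item $\cU$-almost all pairs have the same $U'$-profile as the given pair; and
\item $U'$ has the property in Lemma~\ref{lm:Adjust} for $\phi_\cU$ and all
coarse kinds.
\end{enumerate}
\end{lm}

\begin{proof}
Otherwise, for each $W \supseteq U$ choose a $W$-good pair $\pi_W$ for which
this fails. Take an ultrafilter on the directed set of these $W$ that contains
every set $\{W : W \supseteq W'\}$. Let $\cU$ be its image under
$W \mapsto \pi_W$. Then (1) holds. There are finitely many coarse kinds, so
Lemma~\ref{lm:Adjust} gives a $U' \supseteq U$ satisfying (3). For almost every
$W$ we have $W \supseteq U'$, and (2) holds for $\pi_W$. This contradicts the
choice of $\pi_W$.
\end{proof}

\subsection{Proof of the correction lemma}

Take $W$ from Lemma~\ref{lm:Compact}. By \L o\'s's theorem, for almost all $i$
every $W$-profile of a $W$-regular configuration in $H=H_i$ is also the profile
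of a $W$-regular configuration in $\bH$.

Let $K,Y,C,\alpha^0,\alpha$ be as in Lemma~\ref{lm:Correction}. Choose a
surjection $\phi_K:H \to \Theta$ with kernel $K$, and put $t_j:=\phi_K(x_j)$ for
all $j \in J$. Choose a $W$-regular configuration $(\phi^0,\gamma^0)$ in $\bH$
with the same $W$-profile as $(\phi_K,(x_j)_{j \in X})$. Together with
$(\alpha^0_j)_{j \in X}$ it forms a $W$-good pair. Indeed, (G1) follows from
(S1) and (S2), while (G2) and (G3) are the exactness assumptions.

Let $\cU$ and $U'$ be given by Lemma~\ref{lm:Compact} for this pair. Write
$\phi:=\phi_\cU$. For $j \in X$, let $\ell_j \in \Theta$ be the value of
$\phi(\gamma_j)$ for $\cU$-almost all pairs. Note that $\phi$ agrees with
$\phi_K$ on the letters of $U$.

\smallskip\noindent
{\em Step 1: adjusting the limit values.}
We will choose for each $j \in J(K)$ a colour $\sigma(j) \in X$ of the same
kind, with $\sigma(j)=j$ for $j \in X$ and $\sigma(j) \in Y$ otherwise. For fine
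$j \notin X$ we take the witness with $t_{\sigma(j)}=t_j$. For the coarse
colours we will arrange that
\begin{equation} \label{eq:Offset}
\phi(\alpha_j)=t_j\,t_{\sigma(j)}^{-1}\,\ell_{\sigma(j)}
\quad \text{for all coarse } j \in J(K).
\end{equation}

If $K \supseteq K_V$, then $\phi_K$ and the homomorphisms of $\cU$-almost all
pairs induce the same map on $H/K_V=\bH/K_V$. So $\phi(\alpha_j)=t_j$ and
$\ell_j=t_j$, and any choice of $\sigma$ will do.

Suppose that $K \not\supseteq K_V$, and let $j \in J(K)$ be coarse, of kind
$\kappa$. Then $L_j \supsetneq K$, so $\alpha^0_j$ has the same $W$-type as
$x_j$, and $\alpha_j \in \alpha^0_jI_{\kappa,W}$. We claim that, for a suitable
$\sigma(j)$, the two sides of \eqref{eq:Offset} lie in the same left coset of
$\phi(I_{\kappa,U'})$.

If $j \in X$, then $\alpha^0_j$, $\gamma^0_j$, and $\cU$-almost all $\gamma_j$
have the same $U'$-type. So $\phi(\alpha_j)^{-1}\ell_j \in \phi(I_{\kappa,U'})$,
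as claimed.

If $j \notin X$, let $T$ be the set of values $t_y$ of the witnesses $y$ of kind
$\kappa$. By regularity, $T$ is the image of $I_{\kappa,V}$ both under $\phi_K$
and under the homomorphisms of $\cU$-almost all pairs. In particular, $T$ is a
subgroup. Take $g \in V^+$ of the same kind and $V$-type as $x_j$. Then
$g^{-1}x_j$ and $g^{-1}\alpha_j$ lie in the respective groups $I_{\kappa,V}$, so
$\phi_K(g)^{-1}t_j$ and $\phi(g)^{-1}\phi(\alpha_j)$ lie in $T$. Since
$\phi(g)=\phi_K(g)$, we obtain $\phi(\alpha_j)^{-1}t_j=t_y$ for a witness $y$ of
kind $\kappa$. Put $\sigma(j):=y$. The right-hand side of \eqref{eq:Offset} is
then $\phi(\alpha_j)\ell_y$. We have $\ell_y \in \phi(I_{\kappa,U'})$ because
$\cU$-almost all pairs are $U'$-regular. This proves the claim.

Now apply Lemma~\ref{lm:Adjust}, with a set $W' \supseteq W$ that contains all
letters of $\alpha$. It gives a letter $h$ of kind $\kappa$, with the $W'$-type
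of $1$, such that $\alpha_jh$ satisfies \eqref{eq:Offset}. In particular
$h \in I_{\kappa,W'} \subseteq K_{W'}$. So replacing $\alpha_j$ by $\alpha_jh$
gives a state over $U$ that is close to $\alpha^0$ and has the same values
$w[\alpha,U]$. Doing this for each coarse $j \in J(K)$ in turn, we may assume
\eqref{eq:Offset}.

\smallskip\noindent
{\em Step 2: an orthogonal sequence.}
Let $W_0 \supseteq W$ contain all letters of $\alpha$. We recursively choose
pairs $(\phi_m,\gamma^m,\beta^m)$ for $m \geq 1$, and write $K_m:=\ker\phi_m$.
We require that the $m$-th pair is $W_{m-1}$-good, that it has the same
$W_{m-1}$-profile as $\cU$-almost all pairs, and that
$\phi(\gamma^m_j)=\ell_j$ for all $j \in X$. We obtain $W_m$ from $W_{m-1}$ by
adding the letters $\gamma^m_j$ and setting $K_{W_m}:=K_{W_{m-1}} \cap K_m$.

Thus $\phi_m$ agrees with $\phi$ on the letters of $W_{m-1}$, and
\[ K_mK_{W_{m-1}}=K_mK_V=KK_V. \]
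By \eqref{eq:Pure}, this has two consequences.
\begin{enumerate}
\item[(a)] Every fine letter $\gamma^m_j$ lies in $K_{W_{m-1}}$.
\item[(b)] A letter of $W_{m-1}$ lies in $K_m$ unless its control contains
$KK_V$.
\end{enumerate}
By (b) and \eqref{eq:Coarse}, $\alpha_j \in K_m$ unless $j$ is a coarse colour
in $J(K)$.

Define $z_m \in \bH^J$ by
\[ z_{m,j}:=\begin{cases}
(\gamma^{2m-1}_{\sigma(j)})^{-1}\gamma^{2m}_{\sigma(j)}
& \text{if $j \in J(K)$ is coarse,}\\
\gamma^{2m}_{\sigma(j)} & \text{if $j \in J(K)$ is fine,}\\
1 & \text{if $j \notin J(K)$.}
\end{cases} \]
All coordinates of $z_m$ lie in $K_{W_{2m-2}}$. For fine colours this is (a),
and for coarse colours it holds because the two pairs have the same
$W_{2m-2}$-profile. They also lie in $K_{2m'}$ for all $m'>m$. For fine colours
this is (b), and for coarse colours the value under $\phi_{2m'}$ is
$\ell_{\sigma(j)}^{-1}\ell_{\sigma(j)}=1$. Hence
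\begin{equation} \label{eq:Orth}
z_{m,j} \in K_{W_0}, \qquad z_{m,j} \in K_{2m'} \text{ for all } m' \neq m.
\end{equation}
Moreover,
\begin{equation} \label{eq:Own}
\phi_{2m}(\alpha_j z_{m,j})=t_j \quad \text{for all } j \in J.
\end{equation}
For coarse $j \in J(K)$ this is \eqref{eq:Offset}. For fine $j \in J(K)$ it
holds because $t_{\sigma(j)}=t_j$. For $j \notin J(K)$ both sides are $1$, the
right-hand side by \eqref{eq:Pure}.

Consider the letters of $W_0$ and those used in the $z_m$. The control of each
of them contains $K_{W_0}$ or some $K_{2m}$. So by \eqref{eq:Orth} the $z_m$ are
orthogonal relative to these letters. Lemma~\ref{lm:Null} gives a finite
nonempty set $S$ such that $\alpha'':=\alpha z_S$ satisfies
\begin{equation} \label{eq:Same}
w[\alpha'',U]=w[\alpha,U] \quad \text{for all words } w.
\end{equation}
By \eqref{eq:Orth} and \eqref{eq:Own}, we have
$\alpha''_j \equiv \alpha_j \bmod K_{W_0}$, and $\phi_{2m}(\alpha''_j)=t_j$ for
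all $m \in S$.

\smallskip\noindent
{\em Step 3: exchanging the last factor.}
Let $m:=\max S$, and abbreviate $\gamma:=\gamma^{2m}$, $\beta:=\beta^{2m}$, and
$W^*:=W_{2m-1}$. For $j \in J(K)$ we have $\alpha''_j=a_j\gamma_{\sigma(j)}$,
where $a_j$ is a product of letters of $W^*$ and their inverses. Define
\[ \alpha'_j:=a_j\beta_{\sigma(j)} \text{ for } j \in J(K), \qquad
\alpha'_j:=\alpha_j \text{ otherwise.} \]

We check that $\alpha'$ is a state over $U$. By (G1) we have
$\alpha' \equiv \alpha'' \bmod K_{W^*}$, and hence
$\alpha' \equiv \alpha \bmod K_{W_0}$. If $j \in J(K)$ and $L_j \supseteq K_U$,
then $L_j \supseteq KK_U=KK_V$. So $j$ is coarse, and its new letters have
control $L_j$. This proves (S1). It also proves (S2) for the old letters and for
the new letters of coarse colours.

For a fine letter $\gamma^{2m'}_{\sigma(j)}$ with $m' \in S$ and $m'<m$, the
isomorphism required in (S2) is induced by $\phi_{2m'}$. Indeed,
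$\phi_{2m'}(\alpha'_l)=\phi_{2m'}(\alpha''_l)=t_l$ for all $l \in J$, and
$\phi_{2m'}$ agrees with $\phi_K$ on the letters of $U$. For a letter of
$\beta_{\sigma(j)}$ we use the isomorphism in (G1). It sends $\alpha'_l$ to the
class of $\phi_{2m}(\alpha''_l)=t_l$, and each letter $u$ of $U$ to the class of
$\phi_K(u)$. So (S2) holds.

Let $j \in J(K)$ be coarse with $|H:L_j|<\rho$. Then $\Theta_{\sigma(j)} \neq 1$.
By (G1), (G2), and the choice of profiles, the element $\beta_{\sigma(j)}$ and
all the $\gamma^{m'}_{\sigma(j)}$ with $m' \geq 1$ have the same $W$-type. Hence
$\alpha'_j \in \alpha_jI_{\kappa_j,W}$, and $\alpha'$ is close to $\alpha^0$.

\smallskip\noindent
{\em Step 4: the effect on words.}
Let $w$ be as in item (1) of the lemma. Substitute for each colour
$j \in J(K)$ the product of $a_j$ with the variable $\sigma(j)$, and for each
other colour $j$ the element $\alpha_j$. This gives a word in $X$ and $W^*$ to
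which (G2) applies. Here we use that $\sigma$ preserves kinds and that
$\sigma^{-1}(j)=\{j\}$ for $j \in C$. So $w[\alpha',U]=w[\alpha'',U]$, and (1)
follows from \eqref{eq:Same}.

For item (2), let $\xi$ be given by a set $U^\circ$ of letters of $U$, a word
$w$, and tuples $b_1,\ldots,b_k$. Put $a:=(a_j)_{j \in X}$. On $X$ we have
$\alpha''=a\gamma$ and $\alpha'=a\beta$. We claim that
\[ \xi'(y):=\xi(ay)-\xi(y) \]
is an entry of depth $k+1$ over $W^*$ for $(K_{2m},X)$. Its tuples are
$b_1,\ldots,b_k,a$, and its letters are those of $U^\circ$ and those of the
$a_j$ with $j \in X$.

First, the coordinates of the $b_l$ lie in every $K_{m'}$, because $\phi_{m'}$
agrees with $\phi_K$ on the letters of $U$. Also $a_j \in K_{2m}$, because
$\phi_{2m}(a_j\gamma_j)=t_j=\phi_{2m}(\gamma_j)$. Next, we have
$a_j\gamma_j \equiv x_j \equiv \gamma_j \bmod K_U$. So $a_j$ lies in the
controls of all letters of $U^\circ$, and at most one $b_l$ lies outside any
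such control. Finally, all $b_l$ lie in the controls of the letters of the
$a_j$. For the letters of $\alpha_j$ this is (S2), and the control of any other
such letter contains some $K_{m'}$. So the $k+1$ tuples are orthogonal, and the
claim holds.

By (G3) we have $\xi'(\beta)=\xi'(\gamma)$. Using \eqref{eq:Same}, we find
\[ \xi(\alpha')-\xi(\alpha)=\xi(a\beta)-\xi(a\gamma)=\xi(\beta)-\xi(\gamma). \]
The pair $(\phi_{2m},\gamma,\beta)$ has the same $U$-profile as the pair we
started with. Hence $\xi(\beta)=\xi(\alpha^0)$ and $\xi(\gamma)=\xi(x)$. This
proves (2), and completes the proofs of Lemma~\ref{lm:Correction} and
Theorem~\ref{thm:Tame}. \hfill $\square$

\section{From tame functions to sections} \label{sec:Sections}

\subsection{Extending characters}

Call a function on $A^n$ {\em $q$-local} if it is a sum of functions that each
depend on at most $q$ coordinates. This property is preserved by left and right
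translation.

\begin{lm} \label{lm:Extend}
For every finite group $A$ there is a $q \geq 1$ with the following property.
For all $n$, all subgroups $M \leq A^n$, all primes $p$, and all homomorphisms
$\zeta:M \to \FF_p$, there is a $q$-local function $u:A^n \to \FF_p$ with
\[ u(xm)=u(x)+\zeta(m) \quad \text{for all } x \in A^n,\ m \in M. \]
\end{lm}

\begin{proof}
We may assume that $p$ divides $|A|$, since otherwise $\zeta=0$.

First suppose that $A$ is a $p$-group. Choose a central series
$A=Z_0 \supset \cdots \supset Z_c=1$ with factors of order $p$, and elements
$g_k \in Z_k \setminus Z_{k+1}$. Writing elements of $A$ as
$g_0^{a_0}\cdots g_{c-1}^{a_{c-1}}$ gives coordinates $a_k:A^n \to \FF_p^n$. We
say that a map has {\em bounded degree} if it is given by polynomials whose
degrees are bounded in terms of $A$ only. Multiplication and inversion on $A^n$
have bounded degree.

For any elements $m_1,\ldots,m_s \in A^n$, the map
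\[ \FF_p^s \to A^n, \qquad v \mapsto m_1^{v_1}\cdots m_s^{v_s}, \]
with exponents in $\{0,\ldots,p-1\}$, also has bounded degree. To see this, work
in one factor $A$ and expand $\prod_l(1+(m_l^{v_l}-1))$ in $\FF_p[A]$. Only the
terms that involve fewer than $|A|$ of the $v_l$ survive, and every function on
$A$ extends linearly to $\FF_p[A]$.

Right multiplication by $m \in Z_k^n$ fixes $a_0,\ldots,a_{k-1}$ and adds
$a_k(m)$ to $a_k$. Choose a complement $C_k$ in $\FF_p^n$ to the subspace
$a_k(M \cap Z_k^n)$, and lift a basis of this subspace to elements
$m_{k,l} \in M \cap Z_k^n$. Given $x=x_0$, define successively
\[ x_{k+1}:=x_k\Big(\prod_l m_{k,l}^{v_{k,l}}\Big)^{-1}, \]
where the $v_{k,l}$ are the linear functions of $a_k(x_k)$ that make
$a_k(x_{k+1}) \in C_k$. Then $x_c$ is the unique element of $xM$ with
$a_k(x_c) \in C_k$ for all $k$. So
\[ u(x):=\zeta(x_c^{-1}x)=\sum_{k,l} v_{k,l}\,\zeta(m_{k,l}) \]
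satisfies the required identity. It has bounded degree, so it is $q$-local for
some $q$ that depends only on $A$.

In general, let $M_p$ be a Sylow $p$-subgroup of $M$. It is contained in a
product $A_1 \times \cdots \times A_n$ of Sylow $p$-subgroups of $A$. Choose
maps $A \to A_t$ that commute with right multiplication by $A_t$. Composing
these with the function from the first case, we obtain a $q$-local function
$u_0$ on $A^n$ that satisfies the identity for $m \in M_p$. Then
\[ u(x):=\frac{1}{|M:M_p|}\sum_{mM_p \in M/M_p}\big(u_0(xm)-\zeta(m)\big) \]
is well-defined, is $q$-local, and satisfies the identity for all $m \in M$.
\end{proof}

Suppose that $M \leq H \leq A^n$ and that $H$ has a frame. Averaging each
summand of $u$ over left translation by $Q_p$ preserves the identity in the
lemma. So we may assume that each summand is invariant under $Q_p$ on the left.
After subtracting a constant, we may also assume that $u$ agrees with $\zeta$ on
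$M$. We then write $u_\zeta$ for $u$.

\subsection{Encoding a group with a tensor}

Let $(G,N,T)$ be a triple as in Theorem~\ref{thm:Equivariant}. Write $G=H/N^0$
with $H \leq A^n$, let $N^1 \leq H$ be the preimage of $N$, and choose a frame
of $H$.

Put $A':=A^{dq}$, with $q$ from Lemma~\ref{lm:Extend}. Embed $H$ into a power
$(A')^{n'}$ by using all $dq$-tuples of coordinates. A function of at most $dq$
old coordinates is then a function of one new coordinate.

Let $E'$ be the direct sum of the $\FF_p$ for the primes $p$ dividing $|A|$. Let
$\cF$ be the additive group of all tuples $u=(u_t)_{t=1}^{n'}$ of functions
$u_t:A' \to E'$ with the following two properties:
\begin{itemize}
\item the $p$-component of each function $h \mapsto u_t(h_t)$ on $H$ is
invariant under left multiplication by $Q_p$; and
\item the function $u(h):=\sum_t u_t(h_t)$ on $H$ is invariant under right
multiplication by $N^0$.
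\end{itemize}

\begin{lm} \label{lm:Separate}
Suppose that every $u \in \cF$ is invariant under right multiplication by a
normal subgroup $M$ of $H$. Then $M \subseteq N^0$.
\end{lm}

\begin{proof}
Otherwise, replacing $M$ by a normal subgroup contained in $MN^0$, we may assume
that $M/N^0$ is a chief factor. If it is an abelian $p$-group, choose a nonzero
homomorphism $\zeta:M \to \FF_p$ that vanishes on $N^0$. Then $u_\zeta$ defines
an element of $\cF$ that is not invariant under $M$.

If $M/N^0$ is non-abelian, let $L \supseteq N^0$ be its centraliser, and let $p$
divide its order. By the proof of Lemma~\ref{lm:Generate}, $L$ contains the
kernel of a coordinate projection. So the $\FF_p$-valued indicator function of
$Q_pL$ defines an element of $\cF$. It is not invariant under $M$, because
$ML/L \cong M/N^0$ is not a $p'$-group.
\end{proof}

Let $p$ be the characteristic of $\FF$. The pullback of $T$ to $N^1$ is an
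$\FF$-linear combination of products $\zeta_1(h_1)\cdots\zeta_d(h_d)$, where the
$\zeta_l:N^1 \to \FF_p$ are homomorphisms. Replacing each $\zeta_l$ by
$u_{\zeta_l}$ extends it to a function $\tilde T:H^d \to \FF$. This function is
a sum of $Q_p^d$-invariant functions of one new coordinate.

Now let $\tilde H:=H \times \cF$. This is a subgroup of $B^{n'}$, where
$B:=A' \times (E')^{A'}$. We give it the frame with Hall subgroups
$Q_p \times \cF_{p'}$, and the function
\[ f\big((h_1,u^1),\ldots,(h_d,u^d)\big):=
\big(u^1(h_1),\,\tilde T(h_1,\ldots,h_d)\big) \in E:=E' \oplus \FF. \]
Then $f$ is tame. The groups $B$ and $E$ depend only on $A$, $\FF$, and $d$.

\subsection{Proof of the equivariant restriction theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Equivariant}]
Apply the construction above to each triple $(G_i,N_i,T_i)$. Then apply
Theorem~\ref{thm:Tame} with the four normal subgroups
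\[ \tilde H_i, \qquad H_i \times 0, \qquad N^1_i \times 0, \qquad
1 \times \cF_i. \]
We obtain $i<j$ and a subgroup $\Lambda \leq \tilde H_i \times \tilde H_j$. Put
\[ \Lambda_1:=\Lambda \cap (H_i \times H_j), \quad
\Lambda_2:=\Lambda \cap (N^1_i \times N^1_j), \quad
\Lambda_3:=\Lambda \cap (\cF_i \times \cF_j). \]
These project onto $H_i$, $N^1_i$, and $\cF_i$, respectively. Comparing the
first components of $f_i$ and $f_j$, we find that $u(h)=u'(h')$ for all
$(h,h') \in \Lambda_1$ and $(u,u') \in \Lambda_3$.

Let $M^0$ be the set of $h \in H_i$ such that $(h,h') \in \Lambda_1$ for some
$h' \in N^0_j$. It is a normal subgroup of $H_i$. Every $u' \in \cF_j$ is
invariant under $N^0_j$, so every $u \in \cF_i$ is invariant under $M^0$. By
Lemma~\ref{lm:Separate} we have $M^0 \subseteq N^0_i$.

Hence the image of $\Lambda_1$ in $G_i \times G_j$ is the graph of a surjective
homomorphism $\pi$ from a subgroup $S$ of $G_j$ onto $G_i$. Let $M$ be the image
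of $\Lambda_2$ in $G_j$. Then $M$ is normal in $S$, it is contained in $N_j$,
and $\pi(M)=N_i$. Finally, the second components of $f_i$ and $f_j$ agree on
$\Lambda_2^d$. This says that $T_j=T_i \circ \pi^d$ on $M^d$.
\end{proof}

\end{document}
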